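\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem*{example*}{Example}
\newtheorem{condition}{Condition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\inj}{inj}

\title{Graphon Estimation in Networks with Bounded Average Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
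\maketitle

\begin{abstract}
\noindent
This paper determines how accurately a smooth graphon can be estimated from one network on $n$ nodes whose average degree stays bounded. The minimax risk does not vanish in this regime. We show that for almost every H\"older graphon, in the sense of prevalence, the optimal rate is $n^{-\Theta(1/\log\log n)}$. An estimator based on tree counts attains this rate in expected time $n^{1+o(1)}$. Conversely, no estimator improves on it, apart from the constant in the exponent, on more than a negligible set of graphons. The results hold for every finite smoothness, every latent dimension and every positive average degree. They require no Kesten--Stigum condition and no giant component.
\end{abstract}

\section{Introduction}

Graphon models describe networks in which links depend on unobserved node characteristics. Nodes $i=1,\dots,n$ have independent latent types $U_i$, uniform on $\X=[0,1]^d$. Given the types, links form independently with
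\begin{equation}\label{model}
\Prob\big(A_{ij}=1\mid U_1,\dots,U_n\big)=\min\{W(U_i,U_j)/n,\,1\},\qquad i<j .
\end{equation}
The parameter is the \emph{graphon} $W$, an unknown symmetric nonnegative function. The scaling by $1/n$ keeps the expected number of links per node bounded as the network grows \citep{BJR}. Latent type models are used to study social networks \citep{HRH}, community structure \citep{BC}, regression with network data \citep{Auerbach} and network games \citep{PO}.

The difficulty with \eqref{model} is that a typical node has only a few links, so its type cannot be estimated consistently. Most graphon estimators group or sort the nodes, or denoise the adjacency matrix, and their error bounds vanish only if the average degree diverges. \citet[Section 5]{Xu} poses the problem of finding computationally efficient estimators for bounded average degree and characterizing the rate of convergence. In the minimax sense there is no rate to characterize, because certain smooth graphons cannot be told apart from a constant (Example \ref{ex1}). Those graphons are very special, however. The remaining question is what can be achieved outside a negligible set.

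We answer this question. The negligible sets are the \emph{shy} sets of \citet{Christensen} and \citet{HSY}, which extend Lebesgue null sets to function spaces. For almost every H\"older graphon, the best attainable error lies between
\[
n^{-C/\log\log n}\qquad\text{and}\qquad n^{-c/\log\log n},
\]
where $0<c<C$ depend only on the smoothness and on $d$. This is faster than every negative power of $\log n$ and slower than every negative power of $n$.

We prove three results. First, for almost every graphon, the functions generated by trees with $K$ edges resolve the latent space at scale $e^{-cK}$, with coefficients of size at most $K^K$. Second, we use this to construct an estimator that attains the stated rate in the $L^2$ graphon metric and runs in almost linear time. Third, we prove a matching lower bound, in the weaker cut metric, for arbitrary estimators. The lower bound accounts for all the information in the network, including long range dependence within the giant component.

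Section \ref{sec2} describes the model, the notion of a typical graphon and the estimator. Section \ref{sec3} explains informally where the rate comes from. Section \ref{sec4} states the results, and Section \ref{sec5} discusses their scope. Appendix \ref{appA} collects tools for Gaussian kernels, and Appendix \ref{appB} contains the proofs.

\subsection{Literature}

For diverging degrees, minimax rates were obtained by \citet{GLZ}, \citet{KTV} and \citet{KV}, and consistency under weak assumptions by \citet{BCCG}. \citet{Chatterjee} and \citet{Xu} analyze spectral estimators. These results do not give consistency in \eqref{model}. Indeed, the lower bound of \citet{KTV} for step graphons is of constant order there.

Two papers on bounded degree are closest to ours. \citet{BCL} show that each fixed tree density is $\sqrt n$-estimable, and that tree densities identify $W$ if its eigenvalues are simple and no eigenfunction is orthogonal to the constants. They obtain rates for block models, but not for a nonparametric graphon. The idea of estimating $W$ from tree counts is theirs. \citet{ALS} treat graphons under which all nodes have the same expected degree. They give an efficient and consistent estimator of the finite rank part of $W$ above the Kesten--Stigum threshold. We are not aware of an earlier rate for the whole graphon in a nonparametric model with bounded degree.

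Tree densities determine a graphon up to fractional isomorphism \citep{GR,Boker}. The algebra of rooted tree functions that we use comes from that literature, and Theorem \ref{thm-approx} measures how quickly it becomes dense. Prevalence was used to evaluate statistical procedures by \citet{Fraysse}, who found for classical estimators on Besov spaces that the typical rate equals the minimax rate. In the present problem the two differ sharply.

Our proofs adapt several known devices. These are sequential Gaussian conditioning \citep{BM,Bolthausen}, leave-one-out bounds for products of perturbed vectors \citep{BCMV}, auxiliary polynomials that vanish with high multiplicity (see \citealp{DKSS}), spectral averaging \citep{SW}, random projections of sets of finite dimension \citep{HK}, and quadrature through compressed multiplication operators \citep{GW}. A loss of information related to our lower bound appears in the study of random hidden Markov models by \citet{SKLV}.

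\section{Models and Procedures}\label{sec2}

We observe the graph $\D_n=(A_{ij})_{i<j}$ from \eqref{model} and denote its law by $\Prob_W$. Fix $s>0$, and let $\mathcal C^s$ be the H\"older space of order $s$ of symmetric real functions on $\X^2$. Our arguments use only the exponent $\gamma=\min\{s,1\}$. With $|\cdot|$ the maximum norm, put
\[
\|f\|_\gamma=\max\Big\{\|f\|_\infty,\ \sup_{x\ne y}\frac{|f(x)-f(y)|}{|x-y|^\gamma}\Big\},\qquad
\|W\|_\gamma=\sup_y\|W(\cdot,y)\|_\gamma .
\]
For $B\ge2$, let $\mathcal W_B=\{W\in\mathcal C^s: W\ge1/B,\ \|W\|_\gamma\le B\}$.

Types are identified only up to relabeling, so we use the standard graphon metrics \citep[Chapters 8 and 13]{Lovasz}. For graphons on two probability spaces,
\[
\delta_2(W,W')^2=\inf_\nu\iint\big(W(x,y)-W'(x',y')\big)^2\,d\nu(x,x')\,d\nu(y,y'),
\]
where $\nu$ ranges over couplings. The cut metric $\delta_\square$ uses the cut norm in place of the $L^2$ norm, and $\delta_\square\le\delta_2$. Two examples show what can go wrong at bounded degree.

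\begin{example}[Undetectable structure]\label{ex1}
Let $W=1+\frac12\phi\otimes\phi$ with $\phi(x)=\cos(2\pi x_1)$. We apply the second moment argument of \citet{MNS}. Put $Z_i=\phi(U_i)\phi(U_i')$ for independent copies $U_i'$ of the types. The likelihood ratio against the constant graphon $1$ has second moment
\[
\E\prod_{i<j}\Big(1+\frac{Z_iZ_j}{4(n-1)}\Big)\le\E\exp\Big(\frac{(\sum_iZ_i)^2}{8(n-1)}\Big)\le\sqrt2 ,
\]
because the $Z_i$ are independent, centered and bounded by one. Hence no estimator is consistent at both $1$ and $W$.
\end{example}

\begin{example}[Degree heterogeneity]\label{ex2}
If $W=\theta\otimes\theta$, the limiting degree distribution is a Poisson mixture whose mixing variable is proportional to $\theta(U)$. The law of $\theta(U)$ is identified. But recovering a smooth mixing density from a Poisson mixture has logarithmic minimax rates \citep{RR}.
\end{example}

Our results show that both examples understate the information in a typical sparse network.

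\subsection{Framework}

We view $W$ as the operator $(Wf)(x)=\int W(x,y)f(y)\,dy$ on $L^2(\X)$. Each rooted tree $F$ defines a function $f_F$. A single vertex gives $f_F=1$. If the children of the root carry the subtrees $F_1,\dots,F_D$, then
\[
f_F=\prod_{l=1}^D Wf_{F_l}.
\]
The integral $t(F,W)=\int f_F$ is the homomorphism density of $F$.

A \emph{tree polynomial} is a formal linear combination $f=\sum_Fc_FF$, which we also read as the function $\sum_Fc_Ff_F$. Its \emph{order} is the largest number of edges in its trees, and its \emph{size} is $[f]=\sum_F|c_F|$. Multiplying two trees glues their roots, and applying $W$ attaches a new root. Both operations can therefore be performed formally, without knowing $W$.

For a tree $F$ with $v$ vertices, let $\inj(F,\D_n)$ be the number of its injective homomorphisms into $\D_n$, and set
\begin{equation}\label{that}
\widehat t(F)=\frac{n^{v-1}\,\inj(F,\D_n)}{n(n-1)\cdots(n-v+1)} .
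\end{equation}
We extend $\widehat t$ linearly. If $n\ge\|W\|_\infty$, then $\widehat t(f)$ is unbiased for $\int f$. Thus inner products of tree polynomials are estimable, although the functions themselves are not observed.

\subsection{Gaussian process priors}

Let $H^\alpha$ be the Sobolev space of order $\alpha$ on $\X$, and write $\phi\odot\psi=\phi\otimes\psi+\psi\otimes\phi$. We describe typical graphons through the following class of measures.

\begin{condition}[Prior]\label{prior}
The measure $\mu$ is the law of $W^\circ+G$, where $W^\circ\in\mathcal C^s$ is fixed and $G$ is a centered Gaussian element of a separable closed subspace of $\mathcal C^s$. There are an integer $\alpha\ge1$ and a constant $C_0$ such that, for all $\phi,\psi\in H^\alpha$, the Cameron--Martin space $\mathbb H$ of $G$ contains $\phi\odot\psi$ and
\[
\|\phi\odot\psi\|_{\mathbb H}\le C_0\|\phi\|_{H^\alpha}\|\psi\|_{H^\alpha}.
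\]
\end{condition}

\begin{example*}[Mat\'ern priors]
Take an integer $\alpha>s+d$. The Mat\'ern process $G'$ on $\X^2$ with spectral density $(1+\|\zeta\|^2)^{-\alpha}$ has Cameron--Martin space $H^\alpha(\X^2)$, and its paths are H\"older of every order below $\alpha-d$ \citep[Chapter 11]{GV}. So $G(x,y)=G'(x,y)+G'(y,x)$ satisfies Condition \ref{prior}, as does every nonzero multiple of it.
\end{example*}

The center $W^\circ$ is unrestricted. It may be rougher than $G$, and it may be one of the graphons in Examples \ref{ex1} and \ref{ex2}. This freedom leads to statements that do not refer to a prior.

\begin{definition}[Prevalence]
A Borel set $S\subset\mathcal C^s$ is \emph{shy} if some tight Borel probability measure vanishes on every translate of $S$. A property holds for \emph{almost every} graphon if it holds for all nonnegative $W$ outside a shy set.
\end{definition}

Shy sets have empty interior and are closed under countable unions. In finite dimensions they are the Lebesgue null sets \citep{HSY}. The cone of nonnegative graphons has nonempty interior, so it is not shy.

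\subsection{Estimation}\label{sec-est}

The estimator has one tuning constant $\tau>0$. Set
\[
K=\Big\lfloor\frac{\log n}{100\log\log n}\Big\rfloor,\qquad k=\lceil8d/\gamma\rceil+2,\qquad J=\lceil e^{\tau K}\rceil,\qquad\varphi(x)=(1-|x|)_+ .
\]
\begin{enumerate}
\item[$(i)$] \emph{Basis.} Form the matrix $(\widehat t(FF'))$, indexed by the rooted trees with at most $K$ edges. From an orthonormal eigenbasis, keep the vectors $v_l$ with eigenvalues $\lambda_l\ge n^{-1/20}$. Put $e_l=\lambda_l^{-1/2}\sum_Fv_{l,F}F$.

\item[$(ii)$] \emph{Coordinates.} Draw independent standard normal variables $\xi_{al}$, and put $g_a=\sum_l\xi_{al}We_l$ for $a=1,\dots,k$. Compute
\[
\widehat b=\big(\widehat t(e_l)\big)_l,\qquad
\widehat H=\big(\widehat t(e_l\,We_{l'})\big)_{l,l'},\qquad
\widehat M_a=\big(\widehat t(g_ae_le_{l'})\big)_{l,l'} .
\]

\item[$(iii)$] \emph{Blocks.} For each label $i\in\mathbb Z^k$ with $|i|\le J^2$, compute
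\[
\widehat\chi_i=\varphi(J\widehat M_1-i_1)\cdots\varphi(J\widehat M_k-i_k)\,\widehat b,\qquad
\widehat\pi_i=\widehat b^{\,\prime}\widehat\chi_i,\qquad
\widehat\omega_{ii'}=\widehat\chi_i^{\,\prime}\widehat H\widehat\chi_{i'} .
\]
Here $\varphi$ acts on a symmetric matrix through its eigenvalues. Keep the labels with $\widehat\pi_i\ge J^{-4k}$. The estimator $\widehat W$ is the step graphon on these labels with block masses proportional to $\widehat\pi_i$ and values $(\widehat\omega_{ii'})_+/(\widehat\pi_i\widehat\pi_{i'})$.
\end{enumerate}
We set $\widehat W=0$ if a step retains nothing. The functions $g_1,\dots,g_k$ serve as coordinates on the latent space. Step $(iii)$ averages $W$ over a fine grid in these coordinates, without assigning any node to a block.

\section{Motivation}\label{sec3}

This section is heuristic and is not used in the proofs.

A degree distribution contains the densities of stars, which correspond to powers of the single function $W1$. Stars with up to $K$ edges give only $K+1$ functions. Since sampling error limits $K$ to about $\log n/\log\log n$, the resulting resolution is logarithmic, as in Example \ref{ex2}. There are exponentially many trees with $K$ edges. The issue is whether their functions are independent enough to be useful.

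Suppose that we have $N$ linearly independent tree functions $f_a$, with condition number $\kappa$. The products $(Wf_a)(Wf_b)$ give about $N^2$ new functions, which should again be independent if $W$ has no special structure. But $W$ is a smoothing operator, so each application loses a power of $N$. This suggests the recursion
\[
(N,\kappa)\longmapsto(N^2,\kappa^2N^C).
\]
After $j$ rounds, $\log N\asymp2^j$ and $\log\kappa\asymp j2^j$, so that $\log\kappa\asymp\log N\log\log N$. Tree counts tolerate a condition number that is a small power of $n$. The number of usable functions is therefore $N=n^{\Theta(1/\log\log n)}$.

Two further arguments are needed. A space of large dimension need not approximate any given function, so we must produce localized tree polynomials. For the converse, we must show that nodes of high degree, cycles and long range dependence cannot avoid the loss from smoothing.

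\section{Theory}\label{sec4}

Throughout, the constants $c,C,c_1,C_1,\dots$ and $\tau_0$ depend only on $(d,s,\alpha,C_0)$. In particular, they do not depend on $W^\circ$ or on the average degree.

\subsection{Approximation}

For an integer $M$, let $\mathcal I_M$ be the partition of $\X$ into $M^d$ cubes of side $1/M$.

\begin{theorem}[Approximation by Trees]\label{thm-approx}
Suppose Condition \ref{prior} holds. There is $c_1>0$ such that the following holds for $\mu$-almost every $W$ and all $K\ge K_0(W)$. For some integer $M\in[e^{c_1K},e^K]$ and every $I\in\mathcal I_M$, there is a tree polynomial $f$ of order at most $K$ with
\[
[f]\le K^K,\qquad\|f-\one_I\|_2\le M^{-d-1}.
\]
\end{theorem}

Some exceptional set is unavoidable. In Example \ref{ex1}, every tree function is constant.

\subsection{Convergence Rates}

\begin{theorem}[Upper Bound]\label{thm-upper}
Suppose Condition \ref{prior} holds. There is $\tau_0>0$ such that, for each $\tau\in(0,\tau_0]$ and $\mu$-almost every nonnegative $W$,
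\[
\Prob_W\Big(\delta_2(\widehat W,W)>n^{-\tau/(300\log\log n)}\Big)\to0 .
\]
For every bounded graphon, the expected running time of $\widehat W$ is $n^{1+o(1)}$.
\end{theorem}

The probability includes the randomization in the estimator. Running time is measured in arithmetic operations, with the graph given by adjacency lists and a symmetric eigendecomposition charged a cost polynomial in its dimension.

\begin{remark}[Growing degrees]
If the link probabilities are $\rho_nW(U_i,U_j)$ with a known $\rho_n\ge1/n$, then keeping each link with probability $1/(n\rho_n)$ produces \eqref{model}. So the same error bound applies. When the average degree is polylogarithmic in $n$, this bound is smaller than every negative power of the degree.
\end{remark}

\subsection{Optimality}

\begin{theorem}[Lower Bound]\label{thm-lower}
Suppose Condition \ref{prior} holds. There is $C<\infty$ such that, for every $B\ge2$, all $n\ge n_0(B)$ and every possibly randomized estimator $\check W$,
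\[
\int_{\mathcal W_B}\Prob_W\Big(\delta_\square(\check W,W)\le n^{-C/\log\log n}\Big)\,d\mu(W)\le n^{-1/\log\log n}.
\]
\end{theorem}

The proof shows that the law of $\D_n$ is determined, up to vanishing total variation, by the action of $W$ on a space of dimension $n^{O(1/\log\log n)}$. Combining the two bounds gives the main conclusion.

\begin{corollary}[Optimal Rate]\label{cor-main}
For every $s>0$ and $d\ge1$ there are constants $0<c<C$ and a choice of $\tau$ with the following properties.
\begin{enumerate}
\item[$(i)$] For almost every graphon $W\in\mathcal C^s$, we have $\Prob_W\big(\delta_2(\widehat W,W)\le n^{-c/\log\log n}\big)\to1$.
\item[$(ii)$] For any sequence of estimators $\check W_n$ and almost every graphon $W\in\mathcal C^s$, we have $\Prob_W\big(\delta_\square(\check W_n,W)\le n^{-C/\log\log n}\big)\to0$ along $n=2,4,8,\dots$.
\end{enumerate}
\end{corollary}

The same rate governs Bayesian inference with these priors.

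\begin{corollary}[Posterior Contraction]\label{cor-post}
Suppose Condition \ref{prior} holds and $\mu(\mathcal W_B)>0$. Draw $W$ from the prior $\mu(\cdot\mid\mathcal W_B)$, then $\D_n$ from $\Prob_W$, and then $W'$ from the posterior. There are $c,C>0$ such that, with probability tending to one,
\[
n^{-C/\log\log n}<\delta_\square(W',W)\le\delta_2(W',W)\le2n^{-c/\log\log n}.
\]
\end{corollary}

\section{Conclusion}\label{sec5}

A single network with bounded average degree determines almost every smooth graphon to accuracy $n^{-\Theta(1/\log\log n)}$. Counts of small trees suffice to reach this accuracy, and the computation takes almost linear time.

\subsection{Remarks}

The results are asymptotic statements about typical graphons. They give no guarantee at a specified graphon, and the sample size at which the upper bound takes effect depends on $W$. By Example \ref{ex1}, no estimator can be consistent at every smooth graphon. Subclasses such as graphons of finite rank are shy, and they have their own rates.

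We determine the order of the exponent but not its leading constant. The numerical constants in the estimator were chosen to simplify the proofs, and we make no claim about its performance in moderate samples.

\subsection{Extensions}

The tuning of $\widehat W$ uses $d$ and $s$, and a data-driven choice would be useful. It is also natural to ask how the typical rate changes as the average degree grows. Our upper bound continues to hold in that case, but we prove the lower bound only for bounded degree.

\appendix

\section{Appendix: General Theory}\label{appA}

In this appendix $W\sim\mu$, and Condition \ref{prior} holds. We call $q_1,\dots,q_m\in L^2(\X)$ \emph{sequential queries} if each $q_t$ is a measurable function of $Wq_1,\dots,Wq_{t-1}$. The list $(Wq_1,\dots,Wq_m)$ is their \emph{transcript}.

\begin{lemma}[Conditioning]\label{lem-cond}
Condition on the transcript of sequential queries $q_1,\dots,q_m$. Let $h_1,\dots,h_r\in\mathbb H$ satisfy $h_lq_t=0$ for all $l,t$, and $\sum_l\|h_l\|_{\mathbb H}^2\le1$. Then the conditional law of $W$ is that of
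\[
\widetilde W+\sum_{l=1}^rz_lh_l,
\]
where the $z_l$ are independent standard normal variables, independent of $\widetilde W\in\mathcal C^s$.
\end{lemma}

\begin{proof}
For a fixed $q$, let $\mathbb H_q=\{h\in\mathbb H:hq=0\}$. Expanding $G$ in orthonormal bases of $\mathbb H_q$ and $\mathbb H_q^\perp$ gives $G=G_1+G_2$ with independent summands and $G_1q=0$. The space $\mathbb H_q^\perp$ is the closed span of the representers of the functionals $h\mapsto\langle v,hq\rangle$, so $G_2$ is a measurable function of $Gq$. Given $Wq$, the kernel $W$ is therefore Gaussian with Cameron--Martin space $\mathbb H_q$.

The next query is fixed under this conditional law. By induction, $W$ given the transcript is Gaussian with Cameron--Martin space $\bigcap_t\mathbb H_{q_t}$. On that space the operator $\mathrm{Id}-\sum_l\langle h_l,\cdot\rangle_{\mathbb H}h_l$ is positive semidefinite and differs from the identity by finite rank. Take it as the covariance of $\widetilde W$.
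\end{proof}

Whenever we apply Lemma \ref{lem-cond}, we also condition on $\widetilde W$, so that only $z$ is random. For an ordinary polynomial $p$, let $[p]$ be the sum of the absolute values of its coefficients.

\begin{lemma}[Anti-concentration]\label{lem-cw}
Let $p\ne0$ be a polynomial on $\R^N$ of degree at most $D\ge1$, and let $z$ be standard normal. For $\epsilon\in(0,1)$,
\[
\Prob\Big(|p(z)|\le[p]\,\big(\epsilon/(2ND)\big)^D\Big)\le CD\epsilon .
\]
\end{lemma}

\begin{proof}
The inequality of \citet[Theorem 8]{CW} gives $\Prob(|p(z)|\le\epsilon^D\|p\|)\le CD\epsilon$, where $\|p\|^2=\E p(z)^2$ and $C$ is absolute. Expand $p$ in products of monic Hermite polynomials. There are at most $(2N)^D$ terms. Each coefficient is at most $\|p\|$ in absolute value, and each product has $[\,\cdot\,]\le D!$. Hence $[p]\le(2ND)^D\|p\|$.
\end{proof}

\begin{lemma}[Test Functions]\label{lem-bump}
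Let $I\subset\X$ be a cube of side $\ell$, and let $q_1,\dots,q_m\in L^2(\X)$. There is a smooth $\psi$, supported in the interior of $I$ and orthogonal to every $q_t$, such that
\[
\|\psi\|_\infty\le1,\qquad\max\psi\ge\tfrac12,\qquad\int\psi^2\ge\int\psi^3\ge c\,\ell^d/m,\qquad\|\psi\|_{H^\alpha}\le C(m/\ell)^\alpha .
\]
\end{lemma}

\begin{proof}
Divide $I$ into $\lceil(100m)^{1/d}\rceil^d$ equal cubes. In the $r$th cube, place a rescaled copy $b_r$ of a fixed nonnegative smooth bump with maximum one. The vectors $v$ for which $\sum_rv_rb_r$ is orthogonal to all $q_t$ form a subspace of codimension at most $m$. The squared distances of the coordinate vectors from this subspace sum to at most $m$. So one coordinate vector is within distance $1/10$ of its projection $v$. Then $\|v\|_{\ell^2}\le1$, one entry of $v$ is at least $0.9$, and $\sum_rv_r^3\ge0.9^3-0.1^3$. Take $\psi=\sum_rv_rb_r$.
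\end{proof}

\begin{lemma}[Approximate Range]\label{lem-range}
For fixed $e\in H^\alpha$ and $t>0$, the function $h=W(W^2+t^2)^{-1}e$ satisfies
\[
\|h\|_2\le\|e\|_2/t,\qquad\E\|Wh-e\|_2^2\le Ct\|e\|_{H^\alpha}^2 .
\]
\end{lemma}

\begin{proof}
By homogeneity, assume $\|e\|_2=1$. Put $F=\langle e,(W-\mathrm it)^{-1}e\rangle$. The spectral theorem gives the first bound, and also $\|Wh-e\|_2^2\le t\operatorname{Im}F$.

By Lemma \ref{lem-cond} with no queries, $W=\widetilde W+\sigma z\,e\otimes e$ with $\sigma=c\|e\|_{H^\alpha}^{-2}$. Define $\widetilde F$ in the same way from $\widetilde W$. The resolvent identity gives $F=1/(\sigma z+1/\widetilde F)$, and $\operatorname{Im}(1/\widetilde F)<0$. So $\operatorname{Im}F$, as a function of $\sigma z\in\R$, is positive with integral $\pi$. The density of $\sigma z$ is at most $1/\sigma$, and therefore $\E\operatorname{Im}F\le\pi/\sigma$.
\end{proof}

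\section{Appendix: Proofs}\label{appB}

\subsection{Approximation}

Define indexed families of tree functions by
\[
\mathcal B_0=\{1\},\qquad\mathcal B_1=\{W1,(W1)^2\},\qquad\mathcal B_{j+1}=\{(Wf_a)(Wf_b):a\le b\}\quad(j\ge1),
\]
where $f_1,\dots,f_{N_j}$ are the members of $\mathcal B_j$. Thus $N_1=2$ and $N_{j+1}=N_j(N_j+1)/2$. By induction, the trees in $\mathcal B_j$ have at most $2^{j+1}-2$ edges, and for $j\ge1$,
\begin{equation}\label{Nj}
2^{2^j/8}\le N_j\le2^{2^j},\qquad N_0+\dots+N_j\le3N_j .
\end{equation}
For the lower bound, use $N_3=6$ and $N_{j+1}/2\ge(N_j/2)^2$.

The members of $\mathcal Q_j=\mathcal B_0\cup\dots\cup\mathcal B_{j-1}$ are sequential queries, and their transcript determines $\mathcal B_j$. Let $\kappa_j\in[1,\infty]$ be the least $\kappa\ge1$ for which there are $\phi_1,\dots,\phi_{N_j}$ with
\begin{equation}\label{dual}
\phi_a\perp\mathcal Q_j,\qquad\langle\phi_a,f_b\rangle=\one\{a=b\},\qquad\|\phi_a\|_{H^\alpha}\le\kappa .
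\end{equation}
Orthogonality and inner products refer to $L^2(\X)$. If $\psi\perp\mathcal Q_{j+1}$, then
\begin{equation}\label{shift}
(\psi\odot\phi_a)q=0\quad(q\in\mathcal Q_j),\qquad(\psi\odot\phi_a)f_b=\one\{a=b\}\,\psi .
\end{equation}
Put $L_j=2^{j2^j}$.

\begin{lemma}\label{lem-growth}
Almost surely, $\kappa_j\le L_j^{C_1}$ for all large $j$.
\end{lemma}

\begin{proof}
If $\psi\ne0$ is smooth with integral zero, then $\langle\psi,W1\rangle$ is a nondegenerate Gaussian variable, since $\psi\odot1\in\mathbb H$. So the continuous function $W1$ is almost surely nonconstant, and $1,W1,(W1)^2$ are linearly independent. As $H^\alpha$ is dense in $L^2$, we get $\kappa_1<\infty$.

Condition on the transcript of $\mathcal Q_j$, suppose that $\kappa_j<\infty$, and write $N=N_j$. Choose $N_{j+1}\le N^2$ distinct cubes of $\mathcal I_{N^2}$. Lemma \ref{lem-bump} gives a function $\psi_i\perp\mathcal Q_{j+1}$ on each of them. Apply Lemma \ref{lem-cond} to the kernels $\sigma\,\psi_i\odot\phi_a$, with $\sigma=N^{-C}/\kappa_j$ and $C$ large enough. By \eqref{shift},
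\[
Wf_a=\widetilde Wf_a+\sigma\sum_iz_{ia}\psi_i .
\]
Consider the square matrix $\Gamma_{i,ab}=\langle\psi_i,(Wf_a)(Wf_b)\rangle$, $a\le b$. The $\psi_i$ have disjoint supports, so row $i$ depends only on $(z_{ia})_a$. Given the other rows, choose a unit vector $v$ orthogonal to them. Its inner product with row $i$ is a quadratic polynomial with leading part
\[
\sigma^2\Big(\int\psi_i^3\Big)\sum_{a\le b}v_{ab}z_{ia}z_{ib}.
\]
This polynomial is almost surely nonzero, so $\Gamma$ is almost surely invertible. By Lemma \ref{lem-cw} with $\epsilon=N^{-3}$, with probability at least $1-C/N$ every row is at distance at least $\kappa_j^{-2}N^{-C}$ from the span of the others. The reciprocals of these distances are the column norms of $\Gamma^{-1}$.

The functions $\phi_{ab}=\sum_i(\Gamma^{-1})_{ab,i}\psi_i$ satisfy the first two requirements of \eqref{dual} at level $j+1$. Hence $\kappa_{j+1}<\infty$ almost surely, and $\kappa_{j+1}\le\kappa_j^2N_j^C$ with probability at least $1-C/N_j$. By \eqref{Nj} and the Borel--Cantelli lemma,
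\[
2^{-j-1}\log\kappa_{j+1}\le2^{-j}\log\kappa_j+C
\]
for all large $j$. Summing over $j$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem-peak}
Almost surely, for all large $j$ and every $I\in\mathcal I_{L_j}$, there is a tree polynomial $q_I$ of order at most $Cj2^j$ and size at most $L_j^{Cj}$ such that
\[
q_I\ge0,\qquad\int q_I=1,\qquad\int_{\X\setminus I}q_I\le1/L_j .
\]
\end{lemma}

\begin{proof}
Write $N=N_j$, $L=L_j$ and $u=(Wf_a)_{a\le N}:\X\to\R^N$. Let $\Omega_j$ be the event that $\kappa_j\le L^{C_1}$ and $\max_a\|u_a\|_\gamma\le L$. We have $\|u_a\|_\gamma\le(1+\|W\|_\gamma)^{2^{j+1}}$. So, by Lemma \ref{lem-growth}, almost surely $\Omega_j$ holds for all large $j$.

Condition on a transcript of $\mathcal Q_j$ with $\kappa_j\le L^{C_1}$, and fix $I$. Lemma \ref{lem-bump} gives $\psi\perp\mathcal Q_{j+1}$, supported in $I$, and a point $x_0$ with $\psi(x_0)\ge1/2$. By Lemma \ref{lem-cond} and \eqref{shift},
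\[
u=\widetilde u+\sigma\psi z,\qquad\sigma=L^{-C},\qquad z\text{ standard normal in }\R^N,
\]
where $\widetilde u$ is fixed. In particular, $u=\widetilde u$ outside $I$.

$(i)$ \emph{An auxiliary polynomial.} Let $\Lambda\ge1/\gamma$ be an integer constant, chosen in step $(iv)$. Put $r=8\Lambda dj$ and $D=5r$. Let $\mathcal Y$ be the set of centers of the cubes of $\mathcal I_{L^\Lambda}$ that lie outside $I$. By \eqref{Nj}, $\#\mathcal Y\le L^{\Lambda d}\le N^r$.

For large $j$, there are at most $N^r$ partial derivatives of order below $r$ on $\R^N$. The polynomials of degree at most $D$ form a space of dimension at least $(N/D)^D\ge N^{D/2}>N^{2r}$. So there is such a polynomial $p$, with $[p]=1$, whose derivatives of order below $r$ vanish at $\widetilde u(y)$ for all $y\in\mathcal Y$. It does not depend on $z$.

$(ii)$ \emph{Values outside $I$.} Suppose that $\Omega_j$ holds. For $x\notin I$ there is $y\in\mathcal Y$ with $|u(x)-u(y)|\le L^{1-\gamma\Lambda}\le1$. The polynomial $v\mapsto p(u(y)+v)$ has $[\,\cdot\,]\le(1+L)^D$ and no monomial of degree below $r$. Hence
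\begin{equation}\label{outside}
|p(u(x))|\le L^{2D}L^{(1-\gamma\Lambda)r}\le L^{(3-\gamma\Lambda/5)D}.
\end{equation}

$(iii)$ \emph{The value at $x_0$.} Let $\widetilde p(z)=p(\widetilde u(x_0)+\sigma\psi(x_0)z)$. Undoing the affine substitution gives
\[
1=[p]\le[\widetilde p]\,\big(2(1+|\widetilde u(x_0)|)/\sigma\big)^D .
\]
If $\Omega_j$ holds and $|z|\le L$, then $|\widetilde u(x_0)|\le2L$. Apply Lemma \ref{lem-cw} to $\widetilde p$ with $\epsilon=L^{-d-1}$, noting that $2ND\le L$ for large $j$. Outside an event of probability at most $CDL^{-d-1}$, either $\Omega_j$ fails or $|p(u(x_0))|\ge L^{-C_2D}$. On $\Omega_j$ we also have $\|p\circ u\|_\gamma\le DL^D\le L^{2D}$. The lower bound at $x_0$ then yields
\begin{equation}\label{inside}
\int(p\circ u)^2\ge L^{-C_3D}.
\end{equation}
The constants $C_2$ and $C_3$ do not depend on $\Lambda$.

$(iv)$ \emph{Normalization.} Choose $\Lambda$ so that $2(3-\gamma\Lambda/5)+C_3\le-1$, and set $q_I=(p\circ u)^2/\int(p\circ u)^2$. By \eqref{outside} and \eqref{inside}, its mass outside $I$ is at most $1/L$. Its order is at most $2D\cdot2^{j+1}$ and its size is at most $L^{C_3D}$. The failure probabilities for the $L^d$ cubes add to at most $Cj/L_j$, which is summable in $j$.
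\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-approx}]
Let $L=L_j$, $t=L^{-\gamma/2}$ and $M=\lceil L^c\rceil$, with $c\in(0,1)$ small. For each $I'\in\mathcal I_M$, mollification gives a deterministic function $e$ with
\[
\|e\|_2\le1,\qquad\|e-\one_{I'}\|_2\le M^{-d-1}/3,\qquad\|e\|_{H^\alpha}\le M^C .
\]
Let $h$ be as in Lemma \ref{lem-range}. By Markov's inequality, $\|Wh-e\|_2\le M^{-d-1}/3$ holds for all $I'$, except with probability $M^CL^{-\gamma/2}$. This is summable in $j$ if $c$ is small.

With $q_I$ from Lemma \ref{lem-peak}, define the tree polynomial
\[
f=\sum_{I\in\mathcal I_L}\Big(\int_Ih\Big)Wq_I .
\]
For $y\in I$ we have $\|Wq_I-W(\cdot,y)\|_\infty\le3\|W\|_\gamma L^{-\gamma}$. Since $\|h\|_1\le1/t$, it follows that
\[
\|f-Wh\|_\infty\le3\|W\|_\gamma L^{-\gamma/2}\le M^{-d-1}/3
\]
for small $c$ and large $j$. Thus $\|f-\one_{I'}\|_2\le M^{-d-1}$. For some $C_4\ge1$, the order of $f$ is at most $C_4j2^j$ and $[f]\le2^{C_4j^22^j}$.

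Given a large $K$, take the largest $j$ with $C_4j2^j\le K$. Then $[f]\le2^{jK}\le K^K$. Also $K/(4C_4)\le j2^j\le K$, which gives $e^{c_1K}\le M\le e^K$.
\end{proof}

\subsection{Upper bound}

In this subsection $W\ge0$ is fixed, $B=\max\{2,\|W\|_\gamma\}$ and $n$ is large. Constants in $O(\cdot)$ may depend on $B$, and unlabeled norms of operators are operator norms. We have $K^K\le n^{1/100}$ and $e^{O(K)}=n^{o(1)}$. In particular, there are $n^{o(1)}$ rooted trees with $O(K)$ edges.

\begin{lemma}\label{lem-count}
With probability tending to one, $|\widehat t(f)-\int f|\le n^{-1/3}[f]$ for all tree polynomials $f$ of order at most $3K+1$.
\end{lemma}

\begin{proof}
Let $F$ have $v\le3K+2$ vertices. Two placements of $F$ on disjoint vertex sets are present independently. Two overlapping placements form a connected graph on some number $w<2v$ of vertices, so both are present with probability at most $(B/n)^{w-1}$. There are at most $(v+1)^v$ overlap patterns, each with at most $n^w$ realizations. Hence $\Var\inj(F,\D_n)\le(v+1)^vB^{2v}n$, and $\Var\widehat t(F)\le n^{-0.97+o(1)}$ by \eqref{that}. Chebyshev's inequality and a union bound over $F$ complete the proof.
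\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-upper}]
Let $W$ satisfy the conclusion of Theorem \ref{thm-approx}, with the integer $M=n^{o(1)}$ given there. Condition on a graph for which the bound in Lemma \ref{lem-count} holds. Put $\eta=M^{-\gamma}\log n$ and $\tau_0=c_1\gamma/(50k)$. For $\tau\le\tau_0$,
\begin{equation}\label{eta}
\sqrt{J\eta}=o(J^{-20k}).
\end{equation}

$(i)$ \emph{The basis.} Define $Vv=\sum_lv_le_l\in L^2(\X)$. With probability tending to one, $\max|\xi_{al}|\le\log n$. Then $e_l$ and $g_a$ have size at most $n^{1/40+o(1)}$. By construction, $\widehat t(e_le_{l'})=\one\{l=l'\}$. Since $1/3-3/40>1/4$, Lemma \ref{lem-count} gives
\begin{equation}\label{matrices}
\|V^*V-\mathrm{Id}\|+\|\widehat b-V^*1\|_{\ell^2}+\|\widehat H-V^*WV\|+\max_a\|\widehat M_a-V^*g_aV\|=O(n^{-1/4}),
\end{equation}
where $g_a$ acts by multiplication. In particular, $VV^*$ is within $O(n^{-1/4})$ of the orthogonal projection onto the range of $V$.

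Let $f$ be one of the tree polynomials in Theorem \ref{thm-approx}. Project its coefficient vector onto the discarded eigenvectors, and call the resulting tree polynomial $f^\perp$. Then
\[
\|f^\perp\|_2^2\le\big(n^{-1/20}+n^{-1/3+o(1)}\big)K^{2K}=O(n^{-3/100}).
\]
So each $\one_I$, $I\in\mathcal I_M$, is within $2M^{-d-1}$ of the range of $V$. Let $\Pi$ be the orthogonal projection onto step functions on $\mathcal I_M$. A step function $\sum_Iv_I\one_I$ of unit $L^2$ norm has $\sum_I|v_I|\le M^d$. With $S=V^*\Pi$, we conclude that
\begin{equation}\label{VS}
\|VS-\Pi\|=O(1/M).
\end{equation}

$(ii)$ \emph{The coordinates.} Write $W_x=W(x,\cdot)$ and $\Phi(x)=V^*W_x$. Then $g_a(x)=\xi_a'\Phi(x)$, where $\|\Phi(x)\|_{\ell^2}\le2B$ and $\|\Phi(x)-\Phi(y)\|_{\ell^2}\le2B|x-y|^\gamma$. Apply the Gaussian tail bound to all points and pairs in a grid of mesh $n^{-2/\gamma}$, and use $\|\xi_a\|_{\ell^2}\le n^{o(1)}$ between grid points. With probability tending to one, $g=(g_1,\dots,g_k)$ satisfies
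\begin{equation}\label{gholder}
|g(x)|=O(\log n),\qquad|g(x)-g(y)|=O\big(|x-y|^\gamma\log n+1/n\big)
\end{equation}
uniformly in $x,y$. Hence $\bar g_a=\Pi g_a$ satisfies $\|g_a-\bar g_a\|_\infty=O(\eta)$.

Next take a grid of mesh at most $J^{-2/\gamma}$ with $O(J^{2d/\gamma})$ points. For a pair of grid points with $\|\Phi(y)-\Phi(y')\|_{\ell^2}\ge J^{-1/2}$, the probability that $|g(y)-g(y')|\le4/J$ is at most $(4J^{-1/2})^k$. By the choice of $k$, this happens for no such pair with probability $1-O(1/J)$. Moreover, \eqref{VS} and $\|W_x-\Pi W_x\|_2\le BM^{-\gamma}$ give $\|W_x-V\Phi(x)\|_2=O(\eta)$. Passing to the nearest grid points and using \eqref{gholder}, we obtain, for all $x,x'$,
\begin{equation}\label{inject}
|\bar g(x)-\bar g(x')|\le2/J\quad\Longrightarrow\quad\|W_x-W_{x'}\|_2=O(J^{-1/2}).
\end{equation}

$(iii)$ \emph{An oracle step graphon.} Let $\chi_i=\prod_a\varphi(J\bar g_a-i_a)$ for $|i|\le J^2$. These step functions are nonnegative, and they sum to one by \eqref{gholder}. Put $\pi_i=\int\chi_i$ and $\omega_{ii'}=\langle\chi_i,W\chi_{i'}\rangle$. Let $W^\star$ be the step graphon with masses $\pi_i$ and values $\omega_{ii'}/(\pi_i\pi_{i'})\in[0,B]$, omitting blocks of mass zero.

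Draw a label $Z$ from $\pi$. Given $Z$, draw $X,X'$ independently from the density $\chi_Z/\pi_Z$. Each of $X,X'$ is then uniform on $\X$. Let $(Z',Y,Y')$ be an independent copy of $(Z,X,X')$. We have $W^\star(Z,Z')=\E[W(X',Y')\mid Z,Z',X,Y]$. By Jensen's inequality and the triangle inequality,
\[
\delta_2(W,W^\star)\le\big(\E|W(X,Y)-W(X',Y')|^2\big)^{1/2}\le2\big(\E\|W_X-W_{X'}\|_2^2\big)^{1/2}.
\]
Since $|\bar g(X)-\bar g(X')|\le2/J$, \eqref{inject} gives $\delta_2(W,W^\star)=O(J^{-1/2})$.

$(iv)$ \emph{Estimating the blocks.} Multiplication by $\bar g_a$ commutes with $\Pi$. So \eqref{matrices}--\eqref{gholder} give $\|\widehat M_aS-S\bar g_a\|=O(\eta)$. Both $\widehat M_a$ and $\bar g_a$ are self-adjoint. Differentiating $e^{\mathrm i\theta\widehat M_a}Se^{-\mathrm i\theta\bar g_a}$ in $\theta$ yields
\[
\|e^{\mathrm i\theta\widehat M_a}S-Se^{\mathrm i\theta\bar g_a}\|=O(\min\{1,|\theta|\eta\})=O\big(\sqrt{|\theta|\eta}\big).
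\]
The Fourier transform of $\varphi$ is $O((1+\theta^2)^{-1})$. By Fourier inversion,
\[
\|\varphi(J\widehat M_a-i_a)S-S\varphi(J\bar g_a-i_a)\|=O\big(\sqrt{J\eta}\big).
\]
Apply this $k$ times, starting from $\widehat b=S1+O(n^{-1/4})$. We get $\|\widehat\chi_i-S\chi_i\|_{\ell^2}=O(\sqrt{J\eta})$. Then \eqref{eta}--\eqref{VS} give
\[
|\widehat\pi_i-\pi_i|\le J^{-20k},\qquad|\widehat\omega_{ii'}-\omega_{ii'}|\le J^{-20k}
\]
for all labels.

There are at most $J^{3k}$ labels, so the discarded labels have total $\pi$-mass at most $2J^{-k}$. The block masses of $\widehat W$ and $W^\star$ thus differ by $O(J^{-k})$ in total variation. On retained labels, their values differ by $O(J^{-12k})$. A maximal coupling of the labels gives $\delta_2(\widehat W,W^\star)=O(J^{-k/2})$. Together with step $(iii)$,
\[
\delta_2(\widehat W,W)=O(e^{-\tau K/2})=o\big(n^{-\tau/(300\log\log n)}\big).
\]

$(v)$ \emph{Running time.} Enumerate the embeddings of each tree by adding one leaf at a time. Up to a factor polynomial in $K$, the work is bounded by the total number of embeddings of the subtrees visited. Each subtree has at most $n(1+\|W\|_\infty)^{3K+1}=n^{1+o(1)}$ embeddings in expectation, and there are $n^{o(1)}$ trees. The remaining steps use $n^{o(1)}$ operations on matrices of dimension $n^{o(1)}$.
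\end{proof}

\subsection{Lower bound}

Fix $B\ge2$. Constants in $O(\cdot)$, and the constant $C_B$, may depend on $B$.

A \emph{decorated tree} is a rooted tree with a dyadic cube attached to each vertex. A cube of side $2^{-y}$ has level $y$. The \emph{weight} of a decorated tree is its number of edges plus the sum of the levels of its cubes. Its function is $\one_I\prod_lWf_l$, where $I$ is the cube at the root and the $f_l$ are the functions of the subtrees at the children. Let $E_m$ be the span of the functions of weight at most $m$. Then $E_m$ contains the dyadic step functions of level $m$, and
\[
E_m\subset E_{m+1},\qquad E_mE_{m'}\subset E_{m+m'},\qquad WE_m\subset E_{m+1}.
\]
Counting shapes, levels and cubes shows that there are at most $4^{m+1}\cdot2^{2m+1}\cdot2^{dm}$ decorated trees of weight at most $m$.

We write $\dist$ for distance in $L^1(\X)$. For an integer $m_0\ge1$, chosen in Lemma \ref{lem-message}, and integers $R\ge0$, define
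\[
w_R(m)=\frac\gamma8\,m\min\{R,\log^+(m/m_0)\},\qquad w_R(0)=0 .
\]

\begin{lemma}\label{lem-product}
Let $g_l\in E_{y_l}$ and $\|g_l\|_\gamma\le1$ for $l=1,\dots,D$. For all integers $m,R\ge0$,
\[
\dist\Big(\prod_lg_l,E_m\Big)\le2^D\,2^{\sum_lw_R(y_l)}\,2^{-w_{R+1}(m)-\gamma m/2}.
\]
\end{lemma}

\begin{proof}
The claim is immediate if $m=0$ or $m\ge\sum_ly_l$. Otherwise order the factors so that $y_1\ge y_2\ge\cdots$. Let $\nu$ be a random index in $\{1,\dots,D\}$ with
\[
\Prob(\nu>r)=(m-y_1-\dots-y_r)_+/m,\qquad0\le r\le D .
\]
Its probabilities $p_l=\Prob(\nu=l)$ satisfy $mp_l\le y_l$. Let $\Theta=\max_{r\ge0}(r+1)\Prob(\nu>r)\ge1$. Take a maximizing $r$, and put $y=m\Prob(\nu>r)$, which is a positive integer.

Write $g_l=\bar g_l+(g_l-\bar g_l)$, where $\bar g_l$ is the average of $g_l$ over dyadic cubes of level $y$, and expand the product. A term with at most $r$ factors $g_l-\bar g_l$ is a sum of level $y$ step functions times products of at most $r$ of the $g_l$. It therefore lies in $E_{y+y_1+\dots+y_r}=E_m$. Every other term is bounded by $2^{-\gamma y(r+1)}$. Hence
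\begin{equation}\label{prod1}
\dist\Big(\prod_lg_l,E_m\Big)\le2^D2^{-\gamma\Theta m}.
\end{equation}

Let $\mathsf H=\sum_lp_l\log(1/p_l)$. Gibbs' inequality with the distribution $1/(l(l+1))$ gives
\[
\mathsf H\le\log2+2\,\E\log\nu\le\log2+2\sum_{r\ge1}\frac{\Prob(\nu>r)}r\le3\Theta .
\]
The map $v\mapsto\min\{R,v_+\}$ is nondecreasing and $1$-Lipschitz. So
\[
\sum_lw_R(y_l)\ge\sum_lw_R(mp_l)\ge w_R(m)-\frac\gamma8m\mathsf H\ge w_{R+1}(m)-\frac\gamma8m(1+3\Theta).
\]
Since $\Theta\ge1$, this gives $\sum_lw_R(y_l)-w_{R+1}(m)-\gamma m/2\ge-\gamma\Theta m$. Combine this with \eqref{prod1}.
\end{proof}

Let $W\in\mathcal W_B$, and let $T$ be a finite rooted tree of depth at most $R+1$. Attach a point mass on $\X$ to each vertex at depth $R+1$. To every other vertex attach, recursively, the probability density
\begin{equation}\label{message}
\psi\propto e^{-W1}\prod_{l=1}^DW\psi_l,
\end{equation}
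where $\psi_1,\dots,\psi_D$ belong to its $D\ge0$ children. We call the density at the root an \emph{$R$-message} on $T$.

\begin{lemma}\label{lem-message}
There are constants $m_0$ and $\bar a$, and numbers $a_R(T)$, depending on $(B,\gamma)$ but not on $W$, with the following properties.
\begin{enumerate}
\item[$(i)$] Every $R$-message $\psi$ on $T$ satisfies $\dist(\psi,E_m)\le a_R(T)\,2^{-w_R(m)-\gamma m/2}$ for all $m\ge0$.
\item[$(ii)$] The number $a_R(T)$ does not decrease when vertices are added to $T$. For a Galton--Watson tree with $\mathrm{Binomial}(n,B/n)$ offspring, cut at depth $R+1$, we have $\E a_R(T)\le\bar a$ for all $R$ and all $n\ge B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T_1,\dots,T_D$ be the subtrees at the children of the root. For a large constant $C_B$, put $\bar a=C_B\exp(2BC_B)$ and define
\[
a_0(T)=C_B^{D+1},\qquad a_{R+1}(T)=C_B^{D+1}\prod_{l=1}^D\big(1+a_R(T_l)/\bar a\big).
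\]
Monotonicity follows by induction. So does the bound in $(ii)$, because $\E x^D\le e^{Bx}$ for $x\ge1$.

We prove $(i)$ by induction on $R$. The normalizing constant in \eqref{message} is at least $e^{-B}B^{-D}$, and each factor has $\|\cdot\|_\gamma\le B$. For $R=0$ this gives $\|\psi\|_\gamma\le C_B^{D+1}$, and approximation by step functions proves the claim.

Now let $\psi$ be an $(R+1)$-message. For a child $l$, let $\psi_{l,m}\in E_m$ be a best $L^1$ approximation to $\psi_l$. Then
\begin{equation}\label{pieces}
W\psi_l=W\psi_{l,m_0-1}+\sum_{m\ge m_0-1}W(\psi_{l,m+1}-\psi_{l,m}).
\end{equation}
The first term lies in $E_{m_0}$ and has $\|\cdot\|_\gamma\le2B$, and $w_R(m_0)=0$. The $m$th term of the series lies in $E_{m+2}$ and has $\|\cdot\|_\gamma\le2B\dist(\psi_l,E_m)$. Uniformly in $R$ and $m_0$, we have $w_R(m+2)-w_R(m)\le1+\log(m+2)$. We can therefore fix $m_0$ so large that
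\[
\sum_{m\ge m_0-1}2^{w_R(m+2)-w_R(m)-\gamma m/2}\le1/\bar a\qquad\text{for all }R .
\]
By the induction hypothesis, \eqref{pieces} then has the form
\[
W\psi_l=\sum_yg_{l,y},\qquad g_{l,y}\in E_y,\qquad\sum_y2^{w_R(y)}\|g_{l,y}\|_\gamma\le2B\big(1+a_R(T_l)/\bar a\big).
\]
Also $e^{-W1}=\sum_{r\ge0}(-W1)^r/r!$, where $W1\in E_1$ and $w_R(1)=0$. Insert these absolutely convergent series in \eqref{message}, and apply Lemma \ref{lem-product} to each product. This gives
\[
2^{w_{R+1}(m)+\gamma m/2}\dist(\psi,E_m)\le e^BB^D\,e^{2B}\prod_{l=1}^D4B\big(1+a_R(T_l)/\bar a\big).
\]
The right side is at most $a_{R+1}(T)$ if $C_B\ge\max\{e^{3B},4B^2\}$.
\end{proof}

From now on, set
\[
m_n=\Big\lceil\frac{24}\gamma\,\frac{\log n}{\log\log n}\Big\rceil,\qquad R=\lceil\log m_n\rceil,\qquad\ell=(\log n)^{R+3}.
\]
For large $n$ we have $2^{-w_R(m_n)}\le n^{-2}$. Also $\log\ell=O((\log\log n)^2)=o(m_n)$.

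List the decorated trees of weight at most $m_n$ in order of their number of edges. Their functions are then sequential queries. Denote the transcript by $\mathcal T_n(W)$.

\begin{lemma}\label{lem-tv}
For $n\ge n_0(B)$, any $W_0,W_1\in\mathcal W_B$ with $\mathcal T_n(W_0)=\mathcal T_n(W_1)$ satisfy
\[
\|\Prob_{W_0}-\Prob_{W_1}\|_{TV}\le2^{-\gamma m_n/2}.
\]
\end{lemma}

\begin{proof}
$(i)$ \emph{Interpolation.} Put $\Delta=W_1-W_0$ and $W_t=W_0+t\Delta\in\mathcal W_B$. By induction along the list of queries, all $W_t$ have the same transcript and the same space $E_{m_n}$, and $\Delta f=0$ for $f\in E_{m_n}$. In particular, $\Delta(x,\cdot)$ integrates to zero on each dyadic cube of level $m_n$. So $\|\Delta\|_\infty\le2B\,2^{-\gamma m_n}$.

Let $\D^-$ be the graph with the pair $\{1,2\}$ omitted. Differentiate the probability of each graph in $t$. The derivative is a sum over pairs $\{i,j\}$, in which the factor belonging to that pair is replaced by $\pm\Delta(U_i,U_j)/n$. Summing absolute values over graphs and using exchangeability gives
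\begin{equation}\label{interp}
\|\Prob_{W_0}-\Prob_{W_1}\|_{TV}\le n\sup_{t\in[0,1]}\E_{W_t}\big|\E_{W_t}[\Delta(U_1,U_2)\mid\D^-]\big| .
\end{equation}
Fix $t$ and write $W=W_t$. Let $\mathcal S$ be the set of vertices within distance $R$ of $\{1,2\}$ in $\D^-$. By Jensen's inequality, it suffices to bound the right side of \eqref{interp} with $\D^-$ replaced by $\mathcal G=\sigma(\D^-,(U_v)_{v\notin\mathcal S})$.

$(ii)$ \emph{A good event.} Let $\Omega$ be the event on which the following hold.
\begin{enumerate}
\item[(a)] All degrees are at most $\log n$. Hence $\mathcal S$ and its neighbors comprise at most $\ell$ vertices.
\item[(b)] The edges of $\D^-$ that meet $\mathcal S$ form two disjoint trees $T_1,T_2$, rooted at $1$ and $2$.
\item[(c)] $a_R(T_1)\le n$ and $a_R(T_2)\le n$.
\item[(d)] $\sup_x|n^{-1}\sum_vW(x,U_v)-(W1)(x)|\le n^{-1/2}\log n$.
\end{enumerate}
We claim that $\Prob(\Omega^c)=O(\ell/n)$. Given the types, the edges are independent with probabilities at most $B/n$. A binomial tail bound shows that (a) fails with probability $O(1/n)$. Hoeffding's inequality on a grid of mesh $n^{-1/\gamma}$ shows the same for (d).

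If (b) fails, there is a path from $1$ to $2$, or a path from one of them that closes onto itself, with at most $2R+2$ edges. The expected number of these is $O(R^2B^{2R+2}/n)=O(\ell/n)$. When (b) holds, $T_i$ is the breadth-first search tree of vertex $i$, cut at depth $R+1$. That search tree can be coupled to lie inside the Galton--Watson tree of Lemma \ref{lem-message}. By Markov's inequality, the probability that (b) holds and (c) fails is at most $2\bar a/n$. This proves the claim.

$(iii)$ \emph{The conditional law on $\Omega$.} Given $\mathcal G$, the density of $(U_v)_{v\in\mathcal S}$ is proportional to a product over the pairs that meet $\mathcal S$, other than $\{1,2\}$. An edge contributes a factor $W$, and a non-edge contributes $1-W/n$. Put $\zeta(x)=n^{-1}\sum_{v\notin\mathcal S}W(x,U_v)$. By (a), the product of the non-edge factors is
\[
\exp\Big(-\sum_{v\in\mathcal S}\zeta(x_v)+O(\ell^2/n)\Big),
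\]
uniformly in $(x_v)_{v\in\mathcal S}$. Dropping the error term changes the conditional law by $O(\ell^2/n)$ in total variation. By (b), $U_1$ and $U_2$ are independent under the resulting law. Call their densities $\widetilde\psi_1$ and $\widetilde\psi_2$. Then
\[
\E[\Delta(U_1,U_2)\mid\mathcal G]=\langle\widetilde\psi_1,\Delta\widetilde\psi_2\rangle+O\big(\|\Delta\|_\infty\ell^2/n\big).
\]

By (a) and (d), replacing $\zeta$ with $W1$ changes the joint density by a factor $1+O(\ell^2/\sqrt n)$. After this replacement, integrating from the leaves shows that the two marginals are $R$-messages on $T_1$ and $T_2$. Lemma \ref{lem-message} and (c) therefore give
\[
\dist(\widetilde\psi_i,E_{m_n})\le O(\ell^2/\sqrt n)+n\,2^{-w_R(m_n)}=O(\ell^2/\sqrt n).
\]
The kernel $\Delta$ is symmetric and annihilates $E_{m_n}$. Hence
\[
|\langle\widetilde\psi_1,\Delta\widetilde\psi_2\rangle|\le\|\Delta\|_\infty\dist(\widetilde\psi_1,E_{m_n})\dist(\widetilde\psi_2,E_{m_n})=O\big(\|\Delta\|_\infty\ell^4/n\big).
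\]

$(iv)$ \emph{Conclusion.} On $\Omega^c$ we bound the conditional expectation by $\|\Delta\|_\infty$. The right side of \eqref{interp} is thus $O(\ell^4\,2^{-\gamma m_n})$. This is at most $2^{-\gamma m_n/2}$ for large $n$, because $\log\ell=o(m_n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lower}]
Let $W\sim\mu$, and condition on $\mathcal T_n(W)$. There are at most $2^{Cm_n}$ queries. By Lemmas \ref{lem-cond} and \ref{lem-bump},
\[
W=\widetilde W+\sigma z\,\psi\otimes\psi,\qquad\sigma\|\psi\|_2^2\ge2^{-Cm_n}.
\]
The density of four-cycles, $\operatorname{tr}(W^4)$, is a quartic polynomial in $z$ with leading coefficient $(\sigma\|\psi\|_2^2)^4$. By Lemma \ref{lem-cw}, there is $C_5$ such that, for every $v\in\R$,
\begin{equation}\label{fourcycle}
\mu\big(|\operatorname{tr}(W^4)-v|\le2^{-C_5m_n}\mid\mathcal T_n\big)\le2^{-m_n}.
\end{equation}

The counting lemma \citep[Lemma 10.23]{Lovasz} gives $|\operatorname{tr}(W^4)-\operatorname{tr}(W'^4)|\le4B^3\delta_\square(W,W')$ for graphons with values in $[0,B]$. Put $\epsilon_n=2^{-(C_5+1)m_n}$. For large $n$, the values of $\operatorname{tr}(W^4)$ on the part of $\mathcal W_B$ inside any $\delta_\square$-ball of radius $\epsilon_n$ differ by at most $2^{-C_5m_n}$. By \eqref{fourcycle}, each such set has conditional probability at most $2^{-m_n}$.

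A transcript that is produced by no element of $\mathcal W_B$ contributes nothing to the integral. Otherwise fix $W_0\in\mathcal W_B$ with this transcript. Lemma \ref{lem-tv} and Fubini's theorem give
\begin{align*}
\int_{\mathcal W_B}\Prob_W\big(\delta_\square(\check W,W)\le\epsilon_n\big)\,d\mu(W\mid\mathcal T_n)
&\le2^{-\gamma m_n/2}+\int_{\mathcal W_B}\Prob_{W_0}\big(\delta_\square(\check W,W)\le\epsilon_n\big)\,d\mu(W\mid\mathcal T_n)\\
&\le2^{-\gamma m_n/2}+2^{-m_n}.
\end{align*}
The last expression is at most $n^{-1/\log\log n}$ for large $n$, and $\epsilon_n\ge n^{-C/\log\log n}$. Averaging over the transcript completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Let $G$ be the symmetrized Mat\'ern process with $\alpha=\lceil s\rceil+d+1$. Its law is tight, and all constants now depend only on $(s,d)$. The probabilities in the statement are Borel functions of $W$, so the exceptional sets are Borel. It suffices to show that they are $\mu$-null for every $W^\circ$.

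For $(i)$, this is Theorem \ref{thm-upper} with $\tau=\tau_0$. For $(ii)$, the bound in Theorem \ref{thm-lower} is summable along the powers of two. So the conclusion holds for $\mu$-almost every $W$ in $\bigcup_B\mathcal W_B$, which is the set of strictly positive graphons. Finally, the constants belong to $\mathbb H$, so Lemma \ref{lem-cond} gives $\mu(\min W=0)=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-post}]
A posterior draw is a randomized estimator, so the first inequality follows from Theorem \ref{thm-lower}. The pairs $(W,\widehat W)$ and $(W',\widehat W)$ have the same law. By Theorem \ref{thm-upper} and dominated convergence, both $\delta_2(\widehat W,W)$ and $\delta_2(\widehat W,W')$ are at most $n^{-c/\log\log n}$ with probability tending to one. The triangle inequality gives the last bound.
\end{proof}

\end{document}
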